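\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,url}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\tOh}{\tilde{\mathcal{O}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\df}{d_{\mathcal F}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\cl}{\operatorname{cl}}

\title{Near-Optimal Fr\'echet Distance under Transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider matching two polygonal curves with $n$ vertices under the Fr\'echet
distance when one of them may be transformed. For translations in the plane, we
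decide in $\Oh(n^6\log^2 n)$ time whether the distance can be made at most
$\delta$. The best previous bound was $\tOh(n^{7+1/3})$. For any rationally
parameterized class of transformations with $k$ degrees of freedom, we obtain
$\Oh(n^{3k}\log^2 n)$ in place of $\tOh(n^{3k+4/3})$. The main tool is an
algorithm for offline dynamic grid reachability with polylogarithmic time per
update. It also reduces the time for the discrete Fr\'echet distance under
translation from $\tOh(n^{4+2/3})$ to $\tOh(n^4)$.

We then give matching lower bounds for every non-degenerate class in dimension
at least two, including translations, rotations, scalings, rigid motions and
affine maps. Unconditionally, the set of feasible transformations can have
$\Omega(n^{3k})$ connected components. Moreover, an
$\Oh(n^{3k-\varepsilon})$ time algorithm would give an exponential speed-up over
exhaustive search for the satisfiability of arbitrary Boolean formulas of
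subexponential size.
\end{abstract}

\section{Introduction}

Two recordings of the same pen stroke or the same movement rarely share a
coordinate system. To compare them, one minimizes a distance measure over a
class of transformations. We study this problem for polygonal curves and the
continuous Fr\'echet distance, which for two fixed curves with $n$ vertices can
be decided in $\Oh(n^2)$ time~\cite{AG95}.

For translations in the plane, Efrat, Indyk and
Venkatasubramanian~\cite{EIV04} gave an $\tOh(n^{10})$ time
algorithm,\footnote{The notation $\tOh(\cdot)$ suppresses factors
polylogarithmic in $n$.} and Alt, Knauer and Wenk~\cite{AKW01} an $\tOh(n^8)$
time algorithm. Wenk~\cite{Wenk03} obtained $\tOh(n^{3k+2})$ for rationally
parameterized classes with $k$ degrees of freedom, by solving a static problem
on each face of an arrangement of complexity $\Oh(n^{3k})$. Buchin, Buchin,
Huang, Nusser and Wong~\cite{BBHNW25} instead walk through the arrangement while
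maintaining a grid graph. Their bounds, $\tOh(n^{7+1/3})$ for planar
translations and $\tOh(n^{3k+4/3})$ in general, are the best we know of. They
ask whether the cost of an update can be lowered, and whether there is a
non-trivial conditional lower bound. For curves on the real line, Blank et
al.~\cite{BCDKNR25} handle translation and scaling in $\tOh(n^{8/3})$ time.

For the discrete Fr\'echet distance under translation in the plane, the running
time went from $\tOh(n^6)$~\cite{JXZ08} to $\tOh(n^5)$~\cite{BKS15} and then to
$\tOh(n^{4+2/3})$. The last bound is due to Bringmann, K\"unnemann and
Nusser~\cite{BKN21}, who also show that an exponent below $4$ would give a faster
algorithm for $4$-Orthogonal Vectors. Their algorithm, like those
of~\cite{BBHNW25,BCDKNR25}, relies on offline dynamic reachability in an
$N\times N$ grid, which they solve in $\tOh(N^{2/3})$ time per update. They ask
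whether polylogarithmic time is possible. Karczmarz and
W{\l}odarczyk~\cite{KW26} recently reached $\tOh(m^{0.49})$ per update for
general planar digraphs with $m$ vertices. On grids this is slower
than~\cite{BKN21}, and they name $n^{4+o(1)}$ time for the discrete problem as a
goal for further work.

\paragraph*{Our Contribution}
We decide the Fr\'echet distance under any rationally parameterized class with
$k$ degrees of freedom in $\Oh(n^{3k}\log^2 n)$ time (Theorem~\ref{thm:main}).
The algorithm is deterministic and needs no general position assumption. In the
plane this gives $\tOh(n^3)$ for rotations or scalings, $\tOh(n^6)$ for
translations, $\tOh(n^9)$ for rigid motions and $\tOh(n^{18})$ for affine maps.
For the discrete distance we obtain $\Oh(n^{2k}\log^2 n)$, which for planar
translations meets the barrier of~\cite{BKN21}.

We keep the plan of~\cite{BBHNW25}, with a simplified version of their grid. The
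gain comes from processing $U$ offline updates in $\Oh(U\log^2U)$ time
(Theorem~\ref{thm:offline}). We use divide and conquer over time, compressing the
instance to the part that is about to change, as in~\cite{Epp94,CGHPS20}. Such
compression cannot be done with planar digraphs of near-linear size~\cite{KW26},
so we compress the \emph{dual} of the grid. The faces form a two-dimensional
dominance order, and blocking an edge identifies two comparable faces. Our key
lemma is that such identifications keep the order two-dimensional, and that new
coordinates can be found in near-linear time. Dominance orders~\cite{Kam75} and
duality~\cite{IKLS17} are established tools for planar reachability, and dual
barriers serve as certificates for the Fr\'echet distance in~\cite{BKN21b}.

We also show that the exponent $3k$ is the right one for every non-degenerate
class (Definition~\ref{def:nondeg}), in two senses. First, the feasible
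transformations can form $\Omega(n^{3k})$ connected components
(Theorem~\ref{thm:components}). Second, an $\Oh(n^{3k-\varepsilon})$ time
algorithm would solve $3k$-Orthogonal Vectors polynomially faster than
exhaustive search, and would decide the satisfiability of Boolean formulas with
$\nu$ variables and size $2^{o(\nu)}$ in $2^{(1-\Omega(1))\nu}$ time
(Theorem~\ref{thm:lower}). The reduction of~\cite{BKN21} stores two digits in
each coordinate of a translation. We follow this idea and store three, using
events defined by two vertices and an edge.

The lower bound on running time is conditional. We do not base it on the Strong
Exponential Time Hypothesis, since a refutation of the Exponential Time
Hypothesis has been announced~\cite{OpenAI26}. Those hypotheses concern CNF
formulas of bounded width. Following~\cite{AHVW16,AB18}, we reduce from arbitrary
formulas, for which we know of no such speed-up.

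\paragraph*{Structure}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:grid} turns the
freespace into a grid whose edges are controlled by $\Oh(n^3)$ comparisons.
Section~\ref{sec:dominance} solves offline dynamic reachability in this grid.
Section~\ref{sec:transform} generates the updates and proves the upper bounds.
Section~\ref{sec:lower} proves the lower bounds and can be read independently of
Sections~\ref{sec:grid}--\ref{sec:transform}.

\section{Preliminaries}\label{sec:prelim}

A polygonal curve with $n$ vertices is a continuous map $\pi\colon[1,n]\to\R^d$
that is affine between consecutive integers. Its vertices are $\pi_i=\pi(i)$.
Vertices may repeat, so we may assume that the two input curves have the same
number $n\ge2$ of vertices. Their Fr\'echet distance is
\[
\df(\pi,\sigma)=\inf_{f,g}\ \max_{t\in[0,1]}\|\pi(f(t))-\sigma(g(t))\|,
\]
where $f,g\colon[0,1]\to[1,n]$ are continuous non-decreasing surjections. The
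\emph{freespace} is the set of pairs $(t,t')\in[1,n]^2$ with
$\|\pi(t)-\sigma(t')\|\le\delta$. The square
$C_{i,j}=[i,i+1]\times[j,j+1]$ is a \emph{cell}.

\begin{fact}[\cite{AG95}]\label{fact:ag}
The freespace within a cell is convex. We have $\df(\pi,\sigma)\le\delta$ if and
only if the freespace contains a path from $(1,1)$ to $(n,n)$ that is
non-decreasing in both coordinates.
\end{fact}

Following Wenk~\cite{Wenk03}, a class $\T=\{\tau_x: x\in\R^k\}$ of affine maps of
$\R^d$ is \emph{rationally parameterized with $k$ degrees of freedom} if each of
the $d^2+d$ coefficients of $\tau_x$ is a quotient of polynomials in $x$ of
constant degree, and the denominators vanish nowhere. The class is fixed, so
$k\ge1$ and $d$ are constants. A finite union of such classes, such as all
rotations, is handled one class at a time. A parameter $x$ is \emph{feasible} if
$\df(\pi,\tau_x(\sigma))\le\delta$. The decision problem asks whether a feasible
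parameter exists.

We work in the real RAM. A set is \emph{simple} if it is semi-algebraic and has
constant description complexity. Points are stored as simple singletons, and
their coordinates can be compared in constant time. We use quantifier
elimination and cylindrical algebraic decomposition in the following form.

\begin{fact}[\cite{BPR06,BCR98}]\label{fact:cad}
A set defined by a first-order formula of constant size and degree over the reals
is simple, and a quantifier-free description can be found in constant time. In
constant time, a simple set can be partitioned into $\Oh(1)$ connected simple
\emph{pieces}, each given with its dimension and a sample point. Every
one-dimensional piece is an \emph{arc}, that is, the graph of a continuous map
over an open interval of one coordinate axis. Finally,
$\dim(\cl(A)\setminus A)<\dim A$ for every non-empty semi-algebraic set $A$.
\end{fact}

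\section{From freespace reachability to grid reachability}\label{sec:grid}

In this section the two curves are fixed. We describe vertical cell sides and
rows. All definitions apply to horizontal sides and columns with the roles of
$\pi$ and $\sigma$ exchanged.

For $1\le i\le n$ and $1\le j<n$, the free part of the side
$V_{ij}=\{i\}\times[j,j+1]$ is given by
\[
[a_{ij},b_{ij}]=\{\lambda\in[0,1]:\|\pi_i-\sigma(j+\lambda)\|\le\delta\}.
\]
If this set is empty, we put $a_{ij}=1$ and $b_{ij}=0$. A \emph{route} is a
sequence of cells from $C_{1,1}$ to $C_{n-1,n-1}$ in which each cell is the right
or upper neighbor of the previous one. It \emph{crosses} the sides shared by
consecutive cells. A route is \emph{admissible} if $a_{ij}\le b_{i'j}$ whenever
it crosses $V_{ij}$ and $V_{i'j}$ with $i\le i'$, and the corresponding condition
holds for horizontal sides. The next lemma is well known; see, for
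example,~\cite{AD18}.

\begin{lemma}\label{lem:route}
We have $\df(\pi,\sigma)\le\delta$ if and only if there is an admissible route
and the two \emph{endpoint conditions} $\|\pi_1-\sigma_1\|\le\delta$ and
$\|\pi_n-\sigma_n\|\le\delta$ hold.
\end{lemma}
\begin{proof}
Follow a monotone path in the freespace, and step to a neighboring cell whenever
the path leaves the current one. If it leaves diagonally through a corner, take
two steps at that corner. The path meets the crossed sides of the resulting route
in order. Within a row it does so at non-decreasing free heights, and similarly
within a column. Hence the route is admissible.

Conversely, take an admissible route. On a crossed side $V_{ij}$, choose the point
whose height is the maximum of $a_{lj}$ over the crossed sides $V_{lj}$ with
$l\le i$. This height lies in $[a_{ij},b_{ij}]$. Choose points on horizontal
sides symmetrically, and add $(1,1)$ and $(n,n)$. Consecutive points are free,
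share a cell, and are non-decreasing in both coordinates. By
Fact~\ref{fact:ag}, joining them by segments gives the required path.
\end{proof}

We now replace heights by ranks. With $l$ ranging over $1,\dots,n$, let
\[
\alpha_{ij}=|\{l: b_{lj}<a_{ij}\}|,\qquad \beta_{ij}=|\{l: b_{lj}<b_{ij}\}|.
\]
If $a_{ij}\le b_{i'j}$, then the first set for $i$ is contained in the second set
for $i'$. If $a_{ij}>b_{i'j}$, then it contains that set and also the index $i'$.
Therefore
\begin{equation}\label{eq:rank}
a_{ij}\le b_{i'j}\iff\alpha_{ij}\le\beta_{i'j}.
\end{equation}
Note that $0\le\beta_{ij}\le n-1$. We call the $\Oh(n^3)$ inequalities counted by
the ranks, in all rows and columns, the \emph{comparisons}.

Let $G_K$ be the digraph on $\{0,\dots,K\}^2$ with unit edges pointing right and
up. Some of its edges are \emph{blocked}. An \emph{open path} is a path from
$(0,0)$ to $(K,K)$ with no blocked edge. We take $K=n(n-1)-1$ and partition the
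vertices into \emph{tiles} of $n\times n$ vertices, one for each cell. For
$1<i<n$, the tiles of $C_{i-1,j}$ and $C_{i,j}$ are joined by $n$ edges, which we
number $0,\dots,n-1$ from bottom to top. We block edge $q$ unless
$\alpha_{ij}\le q\le\beta_{ij}$. Vertically adjacent tiles are treated
symmetrically. Edges inside a tile are never blocked.

\begin{lemma}\label{lem:grid}
There is an admissible route if and only if there is an open path.
\end{lemma}
\begin{proof}
The tiles of an open path form a route. Within row $j$, the path crosses the
sides $V_{ij}$ on edges with non-decreasing numbers
$q_i\in[\alpha_{ij},\beta_{ij}]$. Thus $\alpha_{ij}\le\beta_{i'j}$ for $i\le i'$.
Columns are symmetric, so the route is admissible by~\eqref{eq:rank}.

Given an admissible route, cross $V_{ij}$ on the edge whose number is the maximum
of $\alpha_{lj}$ over the crossed sides $V_{lj}$ with $l\le i$, and do likewise in
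columns. By~\eqref{eq:rank} these edges exist and are not blocked. In each tile
the entry vertex is at most the exit vertex in both coordinates, so the two can
be joined inside the tile.
\end{proof}

The ranks, and hence the blocked edges, are defined for any assignment of truth
values to the comparisons, even one that no pair of curves realizes. We may
therefore process simultaneous changes one at a time.

\begin{observation}\label{obs:flip}
At most $\Oh(n^3)$ edges are blocked. Changing the truth value of one comparison
changes one rank by one, and so blocks or unblocks at most one edge.
\end{observation}

\section{From grid reachability to dominance orders}\label{sec:dominance}

We now consider a sequence of $U$ operations on $G_K$ that is known in advance.
Initially no edge is blocked. An operation blocks an edge, unblocks an edge, or
asks whether there is an open path.

\begin{definition}
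A \emph{placement} of a finite set $V$ is a map
$\varphi=(\varphi_1,\varphi_2)\colon V\to\mathbb Z^2$. It \emph{represents} the
preorder in which $u\preceq v$ if and only if $\varphi_1(u)\le\varphi_1(v)$ and
$\varphi_2(u)\le\varphi_2(v)$. A \emph{link} is an unordered pair of
$\preceq$-comparable elements. For a set $\Lambda$ of links, we write
$u\preceq_\Lambda v$ if there is a \emph{chain} $u=h_0,\dots,h_r=v$ in which
every step satisfies $h_i\preceq h_{i+1}$ or $\{h_i,h_{i+1}\}\in\Lambda$.
\end{definition}

We apply this to the unit squares $[a,a+1]\times[b,b+1]$ with integers
$-1\le a,b\le K$. We denote such a square by $(a,b)$ and place it at $(a,-b)$.
Thus $u\preceq v$ means that $v$ is weakly to the right of and below $u$. The two
squares incident to an edge of $G_K$ are comparable, so every edge defines a
link. Let $T^-=\{(-1,-1),(K,K-1)\}$ and $T^+=\{(-1,0),(K,K)\}$.

\begin{lemma}\label{lem:dual}
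Let $\Lambda$ be the set of links of the blocked edges. There is an open path if
and only if no $u\in T^-$ and $v\in T^+$ satisfy $u\preceq_\Lambda v$.
\end{lemma}
\begin{proof}
Paths from $(0,0)$ to $(K,K)$ correspond to non-decreasing integer functions $h$
on $\{-1,\dots,K\}$ with $h(-1)=0$ and $h(K)=K$. For $0\le a<K$, the value $h(a)$
is the height of the step from $a$ to $a+1$. Through $Z=\{(a,b): b<h(a)\}$, these
functions correspond to the sets $Z$ of squares that are upward closed under
$\preceq$, contain $T^-$ and avoid $T^+$. The path uses an edge if and only if
exactly one of its two incident squares is in $Z$. Hence the path is open if and
only if $Z$ is upward closed under $\preceq_\Lambda$. Such a set $Z$ exists if
and only if the upward closure of $T^-$ under $\preceq_\Lambda$ avoids $T^+$.
\end{proof}

The next two lemmas show that links can be absorbed into the placement. Say that
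$u$ is \emph{left of} $v$ if $\varphi_1(u)<\varphi_1(v)$ and
$\varphi_2(u)>\varphi_2(v)$. This relation is transitive, and two elements are
$\preceq$-incomparable if and only if one is left of the other. A \emph{class} is
a maximal set of elements that are mutually related by $\preceq_\Lambda$. Let
$\prec$ be the strict partial order that $\preceq_\Lambda$ induces on the
classes. Write $F\lhd G$ if the classes $F$ and $G$ are $\prec$-incomparable and
every element of $F$ is left of every element of $G$. Let $\rhd$ be the reverse
of $\lhd$.

\begin{lemma}\label{lem:twodim}
Any two distinct $\prec$-incomparable classes are related by $\lhd$ or $\rhd$.
The relations ${<_1}={\prec}\cup{\lhd}$ and ${<_2}={\prec}\cup{\rhd}$ are linear
orders on the classes, and their intersection is $\prec$.
\end{lemma}
\begin{proof}
We first prove the following claim.
\begin{quote}
$(*)$ If $u\preceq_\Lambda v$, and $g$ is $\preceq_\Lambda$-incomparable with
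both $u$ and $v$, then $u$ and $v$ are on the same side of $g$.
\end{quote}
Take a chain $h_0,\dots,h_r$ from $u$ to $v$. If $h_i\preceq g$, then
$u\preceq_\Lambda g$. If $g\preceq h_i$, then $g\preceq_\Lambda v$. Both are
excluded, so each $h_i$ is left or right of $g$. An element left of $g$ is
$\preceq$-incomparable with an element right of $g$. Consecutive elements of a
chain are $\preceq$-comparable, because links join comparable elements. So the
whole chain stays on one side of $g$, which proves~$(*)$.

Applying $(*)$ within each of two incomparable classes gives the first statement
of the lemma. Next, let $F\lhd G\lhd H$. Then $F$ and $H$ are on different sides
of $G$, so they are incomparable by~$(*)$, and $F\lhd H$. Hence $\lhd$ is
transitive.

We finish with the classical argument of Dushnik and Miller~\cite{DM41}. The
relation $<_1$ is a tournament, since two distinct classes are related by exactly
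one of $\prec,\succ,\lhd,\rhd$. A directed triangle in it would have two
consecutive arcs both from $\prec$ or both from $\lhd$, and transitivity would
contradict the third arc. So $<_1$ is a linear order, and the same holds for
$<_2$. They agree precisely on the pairs related by $\prec$.
\end{proof}

\begin{lemma}\label{lem:absorb}
Given a placement of $V$ and a set $\Lambda$ of links with $|V|+|\Lambda|\le m$,
a placement of $V$ that represents $\preceq_\Lambda$ can be computed in
$\Oh(m\log m)$ time.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:twodim}, it suffices to compute the classes and their ranks in
$<_1$ and $<_2$. First merge elements that are placed at the same point.

We build a digraph of size $\Oh(m\log m)$ whose reachability relation on $V$ is
$\preceq$. Sort $V$ lexicographically by $(\varphi_1,\varphi_2)$ and split it into
two halves. Create a directed path with one auxiliary node per element, ordered
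lexicographically by $(\varphi_2,\varphi_1)$. Add an arc from each element of the
first half to its node, and an arc to each element of the second half from its
node. For $u$ in the first half and $v$ in the second, this connects $u$ to $v$
exactly when $u\preceq v$. Recurse on both halves. With presorted lists the
construction takes $\Oh(m\log m)$ time.

Add the links as arcs in both directions and contract the strongly connected
components. In the resulting acyclic digraph, the nodes that contain elements of
$V$ are the classes, and reachability between them is $\prec$. Call the other
nodes auxiliary.

Now delete sources one at a time. As long as there is an auxiliary source, delete
it. When there is none, the sources are exactly the $\prec$-minimal remaining
classes. Among them, delete and output the one whose representative has the
smallest $\varphi_1$. The $<_1$-first remaining class is $\prec$-minimal and is
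left of all other minimal classes, so it is the one we output. Thus the classes
appear in the order $<_1$. Using $\varphi_2$ instead gives $<_2$. Only classes
enter the priority queue, so each pass takes $\Oh(m\log m)$ time.
\end{proof}

\begin{theorem}\label{thm:offline}
All queries in an offline sequence of $U$ operations on $G_K$ can be answered in
$\Oh(U\log^2U)$ time and $\Oh(U\log U)$ space.
\end{theorem}
\begin{proof}
For an interval $I$ of consecutive operations, let $V_I$ consist of
$T^-\cup T^+$ and the squares incident to the edges updated in $I$. Let
$\Lambda_I$ be the set of links of the edges that are blocked just before $I$ and
are not updated in $I$. We halve the sequence recursively, and compute for each
interval $I$ a placement of $V_I$ that represents the restriction of
$\preceq_{\Lambda_I}$ to $V_I$. For the whole sequence, $\Lambda_I$ is empty and
the original placement works.

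Let $I'$ be a half of $I$. Then $V_{I'}\subseteq V_I$ and
$\Lambda_I\subseteq\Lambda_{I'}$. The links in
$\Lambda'=\Lambda_{I'}\setminus\Lambda_I$ belong to edges updated in $I$. So there
are $\Oh(|I|)$ of them, and their ends lie in $V_I$. They are easily found if we
visit the intervals from left to right and keep the current state of each edge.
Their ends are comparable under $\preceq$, hence also under
$\preceq_{\Lambda_I}$. Any chain for $\Lambda_{I'}$ between elements of $V_I$
splits, at the steps that use $\Lambda'$, into chains for $\Lambda_I$ between
elements of $V_I$. Therefore Lemma~\ref{lem:absorb}, applied to the placement of
$V_I$ and to $\Lambda'$, represents $\preceq_{\Lambda_{I'}}$ on $V_I$. We restrict
the result to $V_{I'}$.

If $I$ is a single query, then $\Lambda_I$ consists of the links of all currently
blocked edges. Lemma~\ref{lem:dual} then gives the answer by comparing four pairs
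of points. Each interval costs $\Oh(|I|\log U)$ time and working space, and the
recursion has $\Oh(\log U)$ levels.
\end{proof}

The grid problem of~\cite{BKN21} is stated slightly differently. An $N\times N$
grid has steps right, up and diagonally up-right. An update activates or
deactivates a vertex, and after each update we ask whether a path of active
vertices joins the lower left corner to the upper right corner.

\begin{corollary}\label{cor:bkn}
This problem can be solved for $U$ offline updates in
$\Oh((N^2+U)\log^2(N+U))$ time.
\end{corollary}
\begin{proof}
Map the vertex $(i,j)$, where $0\le i,j<N$, to the vertex $(2i,2j)$ of
$G_{2N-2}$. At every vertex with two odd coordinates, permanently block the edge
entering from the left and the edge leaving upward. From $(2i,2j)$, the next
vertex with two even coordinates on a path can now be $(2i+2,2j)$, $(2i,2j+2)$ or
$(2i+2,2j+2)$, and no other. Deactivate a vertex by blocking the edges incident
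to its image, and apply Theorem~\ref{thm:offline}.
\end{proof}

\section{Fr\'echet distance under transformation}\label{sec:transform}

It remains to produce the updates. Instead of traversing the whole arrangement,
we cover the relevant part of the parameter space by arcs and treat each arc
separately. This is a variant of the usual search for arrangement vertices, and
it is not affected by degeneracies.

\begin{lemma}\label{lem:arcs}
Let $\mathcal S$ be a family of $M$ simple subsets of $\R^k$. One can list
$\Oh(M^{k-1})$ simple points and arcs, in $\Oh(M^k)$ time and $\Oh(M)$ space,
such that every non-empty closed set that is a Boolean combination of members of
$\mathcal S$ meets one of them.
\end{lemma}
\begin{proof}
For sets $P$ and $S$, let
$\partial_PS=P\cap\cl(P\cap S)\cap\cl(P\setminus S)$ be the boundary of $S$
relative to $P$. Each of its points lies in $\cl(A)\setminus A$ for $A=P\cap S$ or
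for $A=P\setminus S$. By Fact~\ref{fact:cad}, $\dim\partial_PS<\dim P$ when $P$ is
a piece and $S$ is simple.

We process a piece $P$ as follows, starting with $P=\R^k$. If $\dim P\le1$, list
$P$. Otherwise list a sample point of $P$, partition $\partial_PS$ into pieces for
each $S\in\mathcal S$, and process all these pieces. The recursion has depth at
most $k-1$ and branching $\Oh(M)$. As the depth is constant, all sets remain
simple. This gives the stated bounds.

Let $F$ be a closed Boolean combination of members of $\mathcal S$. We show by
induction on $\dim P$ that if $P$ meets $F$, then something listed while
processing $P$ meets $F$. This is clear if $\dim P\le1$ or $P\subseteq F$.
Otherwise, since $P$ is connected, there is a point $z\in\partial_PF$. Since $F$
is closed, $z\in F$. If $z$ were in no set $\partial_PS$, then membership in every
$S$, and hence in $F$, would be constant on a neighborhood of $z$ in $P$. So $z$
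lies in a piece of some $\partial_PS$, and the induction hypothesis applies.
\end{proof}

\begin{theorem}\label{thm:main}
For every rationally parameterized class with $k$ degrees of freedom, the
decision problem can be solved in $\Oh(n^{3k}\log^2n)$ time and $\Oh(n^3\log n)$
space. In particular, translations in the plane take $\Oh(n^6\log^2n)$ time.
\end{theorem}
\begin{proof}
For each comparison and each endpoint condition, consider the set of $x\in\R^k$
for which it holds for the curves $\pi$ and $\tau_x(\sigma)$. Each condition
involves $\Oh(1)$ vertices and is first-order definable. So these sets form a
family $\mathcal S$ of $M=\Oh(n^3)$ simple sets. By Lemmas~\ref{lem:route}
and~\ref{lem:grid}, the set $F$ of feasible parameters is a Boolean combination of
them. It is closed, because $\df(\pi,\tau_x(\sigma))$ is continuous in $x$. By
Lemma~\ref{lem:arcs}, it suffices to test $\Oh(M^{k-1})$ points and arcs for
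intersection with $F$.

Consider an arc, parameterized by one coordinate. Each member of $\mathcal S$
meets it in $\Oh(1)$ points and intervals. Sorting all their endpoints cuts the
arc into $\Oh(M)$ points and open intervals, on each of which all conditions are
constant. We block the edges prescribed for the first of these parts and then move
through the parts in order. Each comparison changes $\Oh(1)$ times, so by
Observation~\ref{obs:flip} there are $\Oh(M)$ updates in total. After the updates
for a part are complete, we issue a query if both endpoint conditions hold there.
The arc meets $F$ if and only if some query is answered positively.
Theorem~\ref{thm:offline} answers all queries in $\Oh(M\log^2M)$ time and
$\Oh(M\log M)$ space. A point is treated as an arc with a single part.
\end{proof}

Every real number in this algorithm arises from $\Oh(1)$ input numbers by $\Oh(1)$
arithmetic operations. If the class has rational coefficients and the input
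consists of rationals with $\Oh(\log n)$ bits, the same bounds therefore hold in
the word RAM.

\begin{corollary}\label{cor:discrete}
For the discrete Fr\'echet distance, the decision problem can be solved in
$\Oh(n^{2k}\log^2n)$ time. For translations in the plane this is
$\Oh(n^4\log^2n)$.
\end{corollary}
\begin{proof}
The discrete distance is at most $\delta$ if and only if the corners of the
$n\times n$ grid of Corollary~\ref{cor:bkn} are joined by active vertices, where
$(i,j)$ is active if $\|\pi_i-\tau_x(\sigma_j)\|\le\delta$. Repeat the previous
proof with these $M=n^2$ closed simple sets.
\end{proof}

\begin{corollary}
The value $\delta^*=\inf_x\df(\pi,\tau_x(\sigma))$ can be computed in
$\Oh(n^{3k}\log^4n)$ time. The discrete analogue takes $\Oh(n^{2k}\log^4n)$ time.
\end{corollary}
\begin{proof}
We use parametric search~\cite{Meg83}. The decision algorithm depends on $\delta$
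only through the signs of polynomials in $\delta$ of constant degree. Sort along
all arcs simultaneously with a network of logarithmic depth~\cite{AKS83}. The sign
tests then fall into $\Oh(\log n)$ rounds of $\Oh(M^k)$ independent tests. We
maintain an open interval, initially $(0,\infty)$, whose closure contains
$\delta^*$. In each round, a binary search over the roots with $\Oh(\log n)$ calls
to the decision algorithm shrinks the interval so that it contains no root. In the
end the answer is the same throughout the interval. Then $\delta^*$ is its left
end if the answer is positive, and its right end otherwise.
\end{proof}

\section{From formula satisfiability to Fr\'echet distance}\label{sec:lower}

Some assumption on the class is needed for a lower bound, since its parameters
could be redundant. The dimension matters too, because curves on the line admit
faster algorithms~\cite{BCDKNR25}.

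\begin{definition}\label{def:nondeg}
A rationally parameterized class with rational coefficients is
\emph{non-degenerate} if $d\ge2$ and there is a parameter $x_0$ at which
$\tau_{x_0}$ is invertible and the derivative of $x\mapsto\tau_x$ has rank $k$.
\end{definition}

Translations, rotations, scalings, rigid motions, similarities and affine maps are
all non-degenerate in their usual parameterizations. We fix a non-degenerate class
$\T$. Constants in $\Oh(\cdot)$ may depend on $\T$, and $N$ is a sufficiently
large integer. We write $[N]=\{0,\dots,N-1\}$.

A \emph{digit formula} has $3k$ variables with values in $[N]$, called
\emph{digits}. It is a binary tree of AND and OR gates. Each leaf names a digit
and a set $J\subseteq[N]$, and is true if that digit is not in $J$. The
\emph{size} $s$ is the number of leaves. Given a digit formula with $s\le N$, we
construct curves with $\Oh(Ns^3)$ vertices that can be brought within distance $1$
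if and only if the formula is satisfiable.

We phrase the construction in terms of ordered stabbing~\cite{GHMS93}. A
\emph{word} is a sequence of convex sets, called \emph{letters}. A curve $\gamma$
\emph{visits} the word $H_1\cdots H_r$ if there are times $t_1\le\dots\le t_r$
with $\gamma(t_i)\in H_i$. Repetition lets us visit an intersection of letters.

\begin{lemma}\label{lem:repeat}
If a polygonal curve with at most $m$ edges visits $(H_1\cdots H_r)^{2m}$, then
one of the visiting points lies in $H_1\cap\dots\cap H_r$.
\end{lemma}
\begin{proof}
The curve passes to a new edge at most $m-1$ times. So one of the $m$ consecutive
copies of $(H_1\cdots H_r)^2$ is visited on a single edge. The point that visits
the first $H_r$ of this copy lies between two points of $H_i$ for every $i$. By
convexity it belongs to every $H_i$.
\end{proof}

\subsection{Reading one digit}

We first work with translations in the plane, with coordinates $X$ and $Y$. Let
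$L=N^6$. A point lies in a half-plane \emph{with margin} if it lies in it at
distance at least $1/6$ from the boundary.

\begin{lemma}\label{lem:digit}
Let $u\in\{1,N,N^2\}$ and $J\subseteq[N]$. There is a closed curve $\gamma$ in
$[-7L,7L]^2$ that starts at the origin and has $\Oh(N)$ vertices, and a word $W$
of $\Oh(N)$ open half-planes whose boundaries pass within $7L$ of the origin, with
the following properties. The word starts with $E=\{X>6L\}$ and ends with
$E'=\{X<-6L+uN^2\}$. For all $|x|,|y|\le N^5$:
\begin{enumerate}
\item[(a)] If $\gamma+(x,y)$ visits $W$, then
$\lfloor x/u\rfloor\bmod N\notin J$.
\item[(b)] If $x\in[N^3]+\frac12$ and $\lfloor x/u\rfloor\bmod N\notin J$, then
$\gamma+(x,y)$ visits $W$ with margin.
\item[(c)] Every letter contains with margin one of the four points
$(x\pm7L,y)$ and $(x,y\pm7L)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{lane} has the vertices $z_0,\dots,z_9$ given by $L$ times
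\[
(6,2),\ (1,2),\ (1,-2),\ (-1,-2),\ (-1,2),\ (1,2),\ (1,-2),\ (-1,-2),\ (-1,2),\ (-6,2).
\]
It arrives from the right, runs clockwise almost twice around a rectangle, and
leaves to the left. Lane $w$ is this curve shifted by $(-wuN^2,0)$. The curve
$\gamma$ starts at the origin, follows the lanes $N-1,\dots,0$ joined by segments,
and returns to the origin. For $i,j\in[N]$ define the wedges
\begin{align*}
A_i&=\{X<L+iuN\}\cap\{Y>iuN\},\\
B_j&=\{Y-X<L-(j+1)u\}\cap\{Y+X<L+ju\},\\
C_i&=\{X>-L+(i+1)uN\}\cap\{Y>-iuN\}.
\end{align*}
The word $W$ is obtained from
\[
E\ \ A_{N-1}\cdots A_0\ \ (B_j)_{j\in J\text{ in increasing order}}\ \
C_{N-1}\cdots C_0\ \ E'
\]
by replacing each wedge $H\cap H'$ with $(HH')^{22}$. The letters $E$ and $E'$
will select a lane, and the wedges $A_i$ and $C_i$ a part of that lane. This part
will miss the wedge $B_j$ of the digit. All shifts and all terms containing $u$
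are $\Oh(N^5)=o(L)$, so (c) is immediate.

\emph{Proof of (a).} If $x\le0$, no vertex of $\gamma+(x,y)$ is in $E$. If
$x\ge uN^3$, no vertex is in $E'$. So we can write
\[
x=wuN^2+\xi,\qquad \xi=iuN+\rho,\qquad ju\le\rho<(j+1)u,
\qquad w,i,j\in[N].
\]
Here $j=\lfloor x/u\rfloor\bmod N$. After the translation, lane $w$ is the basic
lane shifted by $(\xi,y)$, and we now use $z_0,\dots,z_9$ for its vertices.

No vertex before lane $w$ is in $E$, and no vertex after it is in $E'$. So the
letters between $E$ and $E'$ are visited on a subcurve with at most $11$ edges. It
consists of the part in $E$ of the edge entering lane $w$, the lane itself, and
the part in $E'$ of the edge leaving it. By Lemma~\ref{lem:repeat}, this subcurve
visits the wedges in order.

Let $t_1$ be the time at which the upward edge $z_3z_4$ passes height $iuN$. Let
$t_2$ be the time at which the downward edge $z_5z_6$ passes height $-iuN$. Before
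$t_1$ the subcurve avoids $A_i$, since $X\ge L+\xi\ge L+iuN$ up to $z_2$, and
$Y\le iuN$ from there on. After $t_2$ it avoids $C_i$, since $Y\le-iuN$ up to
$z_7$, and $X\le-L+\xi<-L+(i+1)uN$ from there on. Hence every $B_{j'}$ with
$j'\in J$ is met between $t_1$ and $t_2$. But $B_j$ is not met in this period:
\begin{itemize}
\item on $z_3z_4$ we have $Y-X\ge L-\rho>L-(j+1)u$;
\item on $z_4z_5$ we have $Y>L$, whereas $Y<L$ throughout $B_j$;
\item on $z_5z_6$ we have $Y+X\ge L+\rho\ge L+ju$.
\end{itemize}
Therefore $j\notin J$.

\emph{Proof of (b).} Decompose $x$ as above. Now
$ju+\frac12\le\rho\le(j+1)u-\frac12$. Let $z'=(-L+\xi,\,iuN+\frac14)$, which lies
on $z_3z_4$, and $z''=(L+\xi,\,-iuN+\frac14)$, which lies on $z_5z_6$. On lane $w$
we visit
\begin{itemize}
\item $E$ at $z_0$, and the wedges $A_{i'}$ with $i'>i$ at $z_1$;
\item the wedges $A_{i'}$ with $i'\le i$ and $B_{j'}$ with $j'<j$ at $z'$, where
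$Y-X=L-\rho+\frac14$;
\item the wedges $B_{j'}$ with $j'>j$ and $C_{i'}$ with $i'\ge i$ at $z''$, where
$Y+X=L+\rho+\frac14$;
\item the wedges $C_{i'}$ with $i'<i$ at $z_8$, and $E'$ at $z_9$.
\end{itemize}
As $j\notin J$, this covers the whole word in order. Every defining inequality
holds with slack at least $1/4$. The distance to each boundary is therefore at
least $1/(4\sqrt2)>1/6$.
\end{proof}

\subsection{Evaluating the formula}

The conditions on $x_0$ are open, so we may take $x_0$ rational. We may also
assume that $\tau_{x_0}$ is the identity: compose the class with
$\tau_{x_0}^{-1}$ on the right, and apply $\tau_{x_0}^{-1}$ to the curve $\sigma$
at the end. For an affine map $\tau(z)=z+Az+b$, let $\dev(\tau)=\|A\|+\|b\|$. We
use the two scales
\[
\mu=N^{-13},\qquad \eta=\mu N^4 .
\]

Let $o$ be the origin and $e_1,\dots,e_d$ the standard basis. Fix $d+1$ affinely
independent rational points, the \emph{sites}, on the sphere of radius $1/4$
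around $o$. The $d(d+1)$ numbers $\langle e_c,\tau(p)-p\rangle$, for sites $p$,
are coordinates on the space of affine maps. By the rank condition, some $k$ of
them are local coordinates on $\T$ near $x_0$. After scaling, we write these as
\[
f_l(\tau)=\mu^{-1}\langle e_{c_l},\tau(p_l)-p_l\rangle,\qquad l=1,\dots,k .
\]
The $3k$ \emph{digits of $\tau$} are $\lfloor f_l(\tau)/u\rfloor\bmod N$ for
$1\le l\le k$ and $u\in\{1,N,N^2\}$. We identify them with the variables of the
formula.

By the inverse function theorem, every vector in $([N^3]+\frac12)^k$ equals
$(f_1(\tau),\dots,f_k(\tau))$ for some $\tau\in\T$ with
$\dev(\tau)=\Oh(\mu N^3)$. Fix one such map for each vector and call these maps
\emph{standard}. Every tuple of digits occurs for a standard map. An affine map is
\emph{close} if $\dev(\tau)\le c_0\eta$, where $c_0$ is the constant from
Lemma~\ref{lem:anchor} below. Standard maps are close.

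The \emph{checkpoint} $Q(p)$ is the intersection of the $2d$ closed unit balls
centered at the points $p\pm(1-\eta)e_c$. It contains the ball of radius $\eta$
around $p$ and is contained in the cube $p+[-\eta,\eta]^d$. If $\tau$ is standard
and $\|p\|=\Oh(1)$, then $\tau(p)\in Q(p)$.

For every node $g$ of the formula we define a word $W_g$ and two closed curves
$\gamma_g$ and $\omega_g$ that start at $o$. The letters are unit balls and
checkpoints. The curve $\gamma_g$ will test the subformula at $g$, while
$\omega_g$ will visit $W_g$ regardless of the digits.

\paragraph*{Leaves}
Suppose that the leaf $g$ tests the digit $(l,u)$ against $J$. Take $\gamma$ and
$W=H_1\cdots H_r$ from Lemma~\ref{lem:digit}. Let $c=c_l$, choose $c'\ne c$, and
define
\[
\iota(X,Y)=p_l+\mu(Xe_c+Ye_{c'}),\qquad
\kappa(z)=\mu^{-1}\bigl(\langle e_c,z-p_l\rangle,\langle e_{c'},z-p_l\rangle\bigr).
\]
The curve $\gamma_g$ goes from $o$ to $p_l$, follows $\iota(\gamma)$, and returns
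to $o$. The curve $\omega_g$ is the same, with $\gamma$ replaced by a closed curve
from the origin that cycles $r$ times through the four points $(\pm7L,0)$ and
$(0,\pm7L)$.

For a half-plane $H=\{\zeta:\langle v,\zeta\rangle>\theta\}$ with $\|v\|=1$, put
$\bar v=v_1e_c+v_2e_{c'}$. Let $\hat H$ be a closed unit ball whose center is
rational, has $\Oh(\log N)$ bits, and lies within $\mu/100$ of
\[
z_H=p_l+\bigl(1+\mu(\theta+\tfrac1{12})\bigr)\bar v .
\]
We set $W_g=Q(p_l)\,\hat H_1\cdots\hat H_r\,Q(p_l)$.

\begin{lemma}\label{lem:ball}
Let $\tau$ be close and let $(x,y)=\kappa(\tau(p_l))$. Then $x=f_l(\tau)$ and
$|x|,|y|\le N^5$. For every letter $H$ of $W$ we have $\kappa(\hat H)\subseteq H$,
and for every $\zeta\in[-7L,7L]^2$,
\[
\zeta+(x,y)\in H\text{ with margin}\ \Longrightarrow\
\tau(\iota(\zeta))\in\hat H\ \Longrightarrow\ \zeta+(x,y)\in H .
\]
\end{lemma}
\begin{proof}
We have $|x|,|y|=\Oh(\eta/\mu)=\Oh(N^4)$. Let
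$\phi(z)=\langle v,\kappa(z)\rangle-\theta$. The component of $z_H-z$ along
$\bar v$ is $1-\mu(\phi(z)-\frac1{12})$. Hence every $z\in\hat H$ has
$\phi(z)\ge\frac1{12}-\frac1{100}$, and in particular $\kappa(z)\in H$.

Now let $z=\tau(\iota(\zeta))$. The linear part of $\tau$ differs from the
identity by $\Oh(\eta)$, so $\kappa(z)=\zeta+(x,y)+\Oh(\eta L)$. Since
$\eta L=N^{-3}$, the second implication follows. For the first, the margin gives
$\phi(z)\ge\frac16-o(1)$. Moreover $\|z-p_l\|=\Oh(\mu L)$, so the component of
$z_H-z$ orthogonal to $\bar v$ is $\Oh(\mu L)$. As $\mu L^2=1/N$, we get
\[
\|z_H-z\|=1-\mu(\phi(z)-\tfrac1{12})+\Oh(\mu^2L^2)\le1-\mu(\tfrac1{12}-o(1)).
\]
Thus $z\in\hat H$.
\end{proof}

\paragraph*{Gates}
Give each gate $g$ its own rational point $q_g$ with $\Oh(\log N)$ bits on the
sphere of the sites. Since $s\le N$, we can keep these points at distance
$\Omega(1/N)$ from each other and from the sites. Let $\ell_g$ be the curve from
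$o$ to $q_g$ and back. We combine the children $1$ and $2$ of $g$ in the manner of
the usual gadgets for subsequence problems. With juxtaposition denoting
concatenation,
\[
W_g=W_1\,Q(q_g)\,W_2,\qquad
\omega_g=\omega_1\,\ell_g\,\omega_2,\qquad
\gamma_g=\begin{cases}
\gamma_1\,\ell_g\,\gamma_2&\text{for AND},\\
\gamma_1\,\ell_g\,\omega_1\,\omega_2\,\ell_g\,\gamma_2&\text{for OR}.
\end{cases}
\]
Every word $W_g$ starts and ends with the checkpoint of a site.

\begin{lemma}\label{lem:formula}
The following hold for every node $g$.
\begin{enumerate}
\item[(a)] If $\tau$ is close and $\tau(\gamma_g)$ visits $W_g$, then the digits
of $\tau$ satisfy the subformula at $g$.
\item[(b)] If $\tau$ is standard, then $\tau(\omega_g)$ visits $W_g$. If its
digits also satisfy the subformula at $g$, then $\tau(\gamma_g)$ visits $W_g$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $g$ be a leaf. Part (b) follows from Lemma~\ref{lem:ball} and
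Lemma~\ref{lem:digit}(b) and~(c), with both checkpoints visited at $\tau(p_l)$.
For (a), suppose that the first checkpoint is visited on the edge from $\tau(o)$
to $\tau(p_l)$. The rest of that edge then lies within $\Oh(\eta)$ of $p_l$. There
both coordinates of $\kappa$ are $\Oh(N^4)$, so this rest avoids $\hat E$. Thus in
every case $\hat H_1=\hat E$ is visited no earlier than the start of
$\tau(\iota(\gamma))$. Symmetrically, $\hat H_r=\hat E'$ is visited no later than
its end. By Lemma~\ref{lem:ball}, $\gamma+(x,y)$ visits $W$, and
Lemma~\ref{lem:digit}(a) applies.

Let $g$ be a gate. The claims in (b) about $\omega_g$ and about AND gates follow
directly by induction. For an OR gate whose first child is true, use $\gamma_1$,
the first copy of $\ell_g$, and $\omega_2$. If the second child is true, use
$\omega_1$, the second copy of $\ell_g$, and $\gamma_2$.

For (a), the curves of the children stay within $\Oh(\mu L)=o(1/N)$ of the
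segments from $o$ to the sites and to the points of other gates. A close map moves
these curves and $\ell_g$ by $\Oh(\eta)=o(1/N)$. So $Q(q_g)$ can only be visited
on a copy of $\tau(\ell_g)$, and $\tau(\ell_g)$ meets no checkpoint of a site. If
$Q(q_g)$ is visited on the copy directly after $\gamma_1$, then $\tau(\gamma_1)$
visits $W_1$, because the last letter of $W_1$ avoids that copy. Likewise, if it
is visited on the copy directly before $\gamma_2$, then $\tau(\gamma_2)$ visits
$W_2$. For an AND gate both cases hold, and for an OR gate at least one does. The
claim follows by induction.
\end{proof}

\subsection{Anchoring the transformation}

Let $\gamma_*$ and $W_*$ belong to the root. We now construct $\pi$ and $\sigma$,
including a prefix that forces the transformation to be close. Fix a rational
simplex with $o$ in its interior, such that the segment from $o$ to its first
vertex contains no site in any dilation. Let $\Delta$ be its dilation by a large
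constant integer $R$, with vertices $b_0,\dots,b_d$.

The curve $\sigma$ runs along the cycle $b_0b_1\cdots b_db_0$, goes to $o$, and
then follows $\gamma_*$. Let $m$ be its number of edges.

A \emph{detour} from a point $p$ for a letter is a closed curve starting at $p$.
For a unit ball, it goes to the center and back. For a checkpoint, it cycles $2m$
times through the $2d$ centers of the defining balls and then returns. Detours
have two properties.
\begin{enumerate}
\item[(D1)] If $z$ lies in the letter and $\|z-p\|\le1$, then the whole detour is
within distance $1$ of $z$. This holds because it holds at the vertices.
\item[(D2)] If $\pi$ contains the detour and is matched to $\tau(\sigma)$ within
distance $1$, then some point matched to the detour lies in the letter. For
checkpoints this is Lemma~\ref{lem:repeat}.
\end{enumerate}

The curve $\pi$ also runs along the cycle $b_0b_1\cdots b_db_0$. At each of the
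two trisection points $p$ of each edge of the cycle, it makes a detour from $p$
for $Q(p)$. It then goes to $o$ and makes a detour from $o$ for each letter of
$W_*$ in turn. This last part stays within distance $2$ of $o$.

Each curve $\omega_g$ has $\Oh(Ns)$ edges, so $m=\Oh(Ns^2)$. The word $W_*$ has
$\Oh(Ns)$ balls and $\Oh(s)$ checkpoints, so $\pi$ has $\Oh(Ns^3)$ vertices. All
coordinates are rationals with $\Oh(\log N)$ bits, and the curves can be
constructed in near-linear time.

\begin{lemma}\label{lem:anchor}
If $R$ is large enough, there is a constant $c_0$ such that every affine map
$\tau$ with $\df(\pi,\tau(\sigma))\le1$ satisfies $\dev(\tau)\le c_0\eta$.
\end{lemma}
\begin{proof}
Until we fix $R$, all hidden constants are independent of $R$. For large $R$, the
curve $\sigma$ lies in $\Delta$, and $\pi$ lies within distance $1$ of $\Delta$.
So each $\tau(b_j)$ is within distance $2$ of $\Delta$. Barycentric coordinates
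with respect to $\Delta$ are $\Oh(1/R)$-Lipschitz, so all such coordinates of
$\tau(b_j)$ are at least $-\Oh(1/R)$.

For each $i$, some point of $\tau(\sigma)\subseteq\tau(\Delta)$ is within distance
$1$ of $b_i$. Hence some vertex $\tau(b_j)$ has $i$th barycentric coordinate at
least $1-\Oh(1/R)$. This vertex is within $\Oh(1)$ of $b_i$. For large $R$,
different indices $i$ give different indices $j$. Thus $\tau$ permutes the
vertices of $\Delta$ up to an error of $\Oh(1)$.

The starting points are matched, so $\tau(b_0)$ is near $b_0$. For $i\ge1$, the
curve $\pi$ comes within $\Oh(1)$ of $b_i$ only between the two trisection points
next to $b_i$. These stretches of $\pi$ occur in the order of $i$, and the
vertices $b_1,\dots,b_d$ occur on $\sigma$ in the same order. Since the matching
is monotone, the permutation is the identity. Consequently $\tau$ moves every
point of $\Delta$ by $\Oh(1)$.

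Consider an edge $b_ib_{i'}$ of the cycle and one of its trisection points $p$. By
(D2), $\tau(\sigma)$ meets $Q(p)$. As $d\ge2$, the edges of the cycle are distinct
edges of $\Delta$, and all other edges of $\sigma$ have distance $\Omega(R)$ from
$p$. So $Q(p)$ contains $\tau((1-\lambda)b_i+\lambda b_{i'})$ for some $\lambda$
within $\Oh(1/R)$ of $1/3$ or of $2/3$, according to the choice of $p$. Fix $R$ so
that the two resulting values of $\lambda$ differ by at least $1/6$.

Let $r_i=\tau(b_i)-b_i$, and let $P$ be the projection onto the orthogonal
complement of the direction of the edge. For both values of $\lambda$ we have
\[
\|(1-\lambda)Pr_i+\lambda Pr_{i'}\|=\Oh(\eta).
\]
Hence $Pr_i$ and $Pr_{i'}$ both have length $\Oh(\eta)$. Each $b_i$ lies on two
non-parallel edges of the cycle, so $\|r_i\|=\Oh(\eta)$. The points $b_i$ are
affinely independent, and therefore $\dev(\tau)=\Oh(\eta)$.
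\end{proof}

\begin{lemma}\label{lem:reduction}
If $\tau$ is an affine map with $\df(\pi,\tau(\sigma))\le1$, then its digits
satisfy the formula. If $\tau$ is standard and its digits satisfy the formula,
then $\df(\pi,\tau(\sigma))\le1$.
\end{lemma}
\begin{proof}
For the first statement, $\tau$ is close by Lemma~\ref{lem:anchor}, and
$\tau(\sigma)$ visits $W_*$ by (D2). The first letter of $W_*$ is the checkpoint
of a site. The part of $\sigma$ before $\gamma_*$ has distance $\Omega(1)$ from
all sites. So $\tau(\gamma_*)$ visits $W_*$, and Lemma~\ref{lem:formula}(a)
applies.

For the second statement, $\tau$ moves each point of $\Delta$ by at most $\eta$.
Traverse the cycle and the edge $b_0o$ on both curves simultaneously. During the
detour at a trisection point $p$, let $\tau(\sigma)$ wait at $\tau(p)\in Q(p)$.
The distance stays at most $1$ by (D1). The remaining curve $\tau(\gamma_*)$ lies
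within distance $1$ of $o$, and visits $W_*$ by Lemma~\ref{lem:formula}(b). Let it
advance from each visiting point to the next, and finally to its end, while $\pi$
waits at $o$. Let it wait at each visiting point while $\pi$ makes the
corresponding detour. By (D1) the distance again stays at most $1$.
\end{proof}

We can now state the two lower bounds.

\begin{theorem}\label{thm:components}
For every non-degenerate class with $k$ degrees of freedom, there are curves with
$n$ vertices whose set of feasible parameters has $\Omega(n^{3k})$ connected
components.
\end{theorem}
\begin{proof}
Let $N$ be even. Take the formula of size $k$ which states that the digit $(l,1)$
is even for every $l$. The curves have $\Oh(N)$ vertices. By
Lemma~\ref{lem:reduction}, every feasible map has $\lfloor f_l\rfloor$ even for
all $l$, and the $(N^3/2)^k$ standard maps with this property are feasible. The
functions $f_l$ are continuous in the parameter, so no two of these maps lie in
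the same component.
\end{proof}

In the \emph{$r$-Orthogonal Vectors} problem, we are given $r$ lists of $N$
vectors in $\{0,1\}^D$. We ask for one vector from each list such that in every
coordinate at least one of the chosen vectors is $0$.

\begin{theorem}\label{thm:lower}
Suppose that for some non-degenerate class with $k$ degrees of freedom, and some
$0<\varepsilon<1$, the decision problem can be solved in
$\Oh(n^{3k-\varepsilon})$ time on rational inputs with $\Oh(\log n)$ bits. Then
\begin{enumerate}
\item[(a)] $3k$-Orthogonal Vectors can be solved in
$N^{3k-\varepsilon}D^{\Oh(1)}$ time, and
\item[(b)] satisfiability of formulas over AND, OR and NOT with $\nu$ variables
and size $s$ can be decided in $2^{(1-\varepsilon/(3k))\nu}s^{\Oh(1)}$ time.
\end{enumerate}
\end{theorem}
\begin{proof}
Every tuple of digits occurs for a standard map. So by Lemma~\ref{lem:reduction},
a digit formula of size $s\le N$ is satisfiable if and only if our curves have a
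feasible parameter for $\delta=1$. We can test this in
$N^{3k-\varepsilon}s^{\Oh(1)}$ time. If $s>N$, exhaustive search takes
$s^{\Oh(1)}$ time.

For (a), let each digit select a vector from one list. Orthogonality is an AND
over the $D$ coordinates of an OR of $3k$ leaves. For (b), push the negations to
the leaves and split the variables into $3k$ groups of at most
$\lceil\nu/(3k)\rceil$ variables. With $N=2^{\lceil\nu/(3k)\rceil}$, a digit
encodes an assignment to one group, and every literal becomes a leaf.
\end{proof}

\section{Conclusion}

The Fr\'echet distance under transformations with $k$ degrees of freedom can be
decided in $\tOh(n^{3k})$ time. For non-degenerate classes, the exponent cannot be
lowered without a faster algorithm for general formula satisfiability. In
particular, under this condition the exponent for translations in $\R^d$ is
exactly $3d$ for all $d\ge2$. This answers both questions raised
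in~\cite{BBHNW25}.

Two questions remain. Theorem~\ref{thm:offline} needs the updates in advance, and
it only concerns paths between two fixed corners of an acyclic grid. Can the
dominance order be maintained online, or can a similar representation handle
general planar digraphs? Also, our hard instances need precision polynomial in
$n$, and almost all of their edges are either very short or overlap many others.
How fast can the distance under transformations be computed for realistic curves,
such as $c$-packed curves?

\end{document}
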